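\documentclass[11pt]{article}

\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{times}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\trace}{trace}
\DeclareMathOperator{\dist}{dist}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{question}[definition]{Question}

\title{A Stochastic Approach\\ to Lattice Packing and Covering Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove new upper bounds for the lattice covering problem and the
lattice packing-covering problem. For every $\eps>0$ and every large
dimension $d$ there is a lattice with covering density at most
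$(\frac12+\eps)d\ln d$ and, at the same time, packing density at least
$c(\eps)d^2 2^{-d}$.

Hence lattices attain the best asymptotic bound known for arbitrary
sphere coverings. Moreover, the lattice packing-covering constant
satisfies $\gamma_d\le 2-(2-o(1))\frac{\ln d}{d}$. Sch\"urmann and
Vallentin asked whether $\gamma_d\ge2$ for some $d$; our bound excludes
all but finitely many dimensions. We also show that the covering bound
holds for a random lattice with probability tending to one. The proofs
use a smoothed version of Klartag's stochastically evolving ellipsoid.
\end{abstract}

\tableofcontents

\section{Overview}

Equal balls centered at the points of a lattice form a packing when they
are small and a covering when they are large. The lattice covering
problem asks how little overlap such a covering can have. The lattice
packing-covering problem asks how close the two critical radii can be.
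Sch\"urmann and Vallentin \cite{SV} gave algorithms for both problems in
a fixed dimension and used them to find record lattices in low
dimensions. They also asked whether there is a dimension in which the
ratio of the two radii is at least $2$ for every lattice.

In this paper we improve the known bounds for both problems in all large
dimensions. The main result, Theorem~\ref{th:main}, provides one lattice
with
\[
\text{covering density}\le\bigl(\tfrac12+\eps\bigr)d\ln d
\qquad\text{and}\qquad
\text{packing density}\ge c(\eps)\,d^2\,2^{-d}.
\]
For this lattice the ratio of the radii is less than $2$.

Section~\ref{sec:notation} fixes the notation. In
Sections~\ref{sec:cov} and~\ref{sec:paccov} we compare our bounds with
earlier ones.

Following Klartag \cite{Kla}, we start with a random lattice $L$ and let
the quadratic form that measures lengths diffuse. A point $x$ is covered
if some vector of the coset $L+x$ becomes short. Section~\ref{sec:random}
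collects what we need about random lattices. In Section~\ref{sec:coset}
we find, in nearly every coset, a large set of vectors whose lengths
react almost independently to a change of the form.

The diffusion is defined in Section~\ref{sec:diffusion}. It slows down in
the direction of every lattice vector that is about to become too short,
and this produces the dense packing. In Section~\ref{sec:point} we show
that the slowdown hardly affects the cosets: the probability that a
typical point stays uncovered is bounded essentially as for a Poisson
process. Section~\ref{sec:results} contains the theorems and the
questions that we leave open.

\section{Basic Concepts and Notations}
\label{sec:notation}

All lattices $L\subseteq\R^d$ have full rank. The \textit{packing radius}
$\lambda(L)$ is half the length of a shortest nonzero vector, and the
\textit{covering radius} is $\mu(L)=\max_x\dist(x,L)$. With $\kappa_d$ the
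volume of the unit ball, the \textit{packing density}, the
\textit{covering density} and the \textit{packing-covering constant} are
\begin{equation}\label{eq:functionals}
\delta(L)=\frac{\lambda(L)^d\kappa_d}{\det L},\qquad
\Theta(L)=\frac{\mu(L)^d\kappa_d}{\det L},\qquad
\gamma(L)=\frac{\mu(L)}{\lambda(L)}
=\Bigl(\frac{\Theta(L)}{\delta(L)}\Bigr)^{1/d}.
\end{equation}
The two problems ask for $\Theta_d=\min_L\Theta(L)$ and
$\gamma_d=\min_L\gamma(L)$.

For a symmetric matrix $Q$ we write $Q[v]=v^tQv$. Let $\mathcal S_0$ be the
space of symmetric $d\times d$ matrices of trace zero, with inner product
$\langle X,Y\rangle=\trace(XY)$. Its dimension is $N=(d-1)(d+2)/2$. To a
nonzero $v\in\R^d$ we attach its \textit{level} $s(v)$, its direction
$\hat v$ and a unit vector $\xi_v\in\mathcal S_0$:
\[
s(v)=d\ln\|v\|,\qquad \hat v=\frac v{\|v\|},\qquad
\xi_v=\sqrt{\tfrac d{d-1}}\,\bigl(\hat v\hat v^t-\tfrac1d I\bigr).
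\]
Then
\begin{equation}\label{eq:xi}
\langle\xi_u,\xi_v\rangle=\frac{d\langle\hat u,\hat v\rangle^2-1}{d-1}.
\end{equation}

Throughout, $d$ is sufficiently large and we use the parameters
\[
\ell=\ln d,\quad T=\ell^{10},\quad \theta=\ell^{-4},\quad
m=\lfloor d\ell^{-20}\rfloor,\quad k=\lfloor d\ell^{-30}\rfloor,\quad
r=\lceil\ell^{19/2}\rceil.
\]
Note that $2kr\le m$ and $r=o(T)$. Let $D$ be the closed ball of radius
$e^{16T/d}=1+o(1)$ about the origin. The letter $C$ denotes absolute
constants. All $o(1)$ terms are uniform in the lattice and in the coset
under consideration.

\section{The Lattice Covering Problem}
\label{sec:cov}

The value of $\Theta_d$ is known for $d\le6$. We refer to \cite{SV} for
$d\le5$. Garber \cite{Gar} recently proved that the six-dimensional
record lattice of \cite{SV} is optimal.

For large $d$, Coxeter, Few and Rogers \cite{CFR} showed that every
covering by equal balls has density at least $(e^{-3/2}+o(1))d$. Table~1
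lists upper bounds for lattices. The third and fourth of them hold for
every convex body, whereas our argument is specific to the ball.

\begin{center}
\begin{tabular}{|l|l|}
\hline
\textbf{source} & \textbf{upper bound for $\Theta_d$}\\
\hline
Rogers \cite{Rog59} & $Cd(\ln d)^{2.047\ldots}$\\
Gao, Liu, Pikhurko, Sun \cite{GLPS} & $Cd(\ln d)^{1.858\ldots}$\\
Li, Liu \cite{LL} & $Cd\ln d\,(\ln\ln d)^{10/3+o(1)}$\\
OpenAI \cite{OAI} & $Cd\ln d$\\
Theorem~\ref{th:main} & $(\frac12+o(1))\,d\ln d$\\
\hline
\end{tabular}
\par\smallskip
\textbf{\textsf{Table 1.}} Lattice sphere coverings in high dimensions.
\end{center}

Without the lattice restriction the best known bound is
$(\frac12+o(1))d\ln d$, due to Dumer \cite{Dum}; see also Bukh, Gao, Liu,
Pikhurko and Sun \cite{BGLPS}. We reach this bound with lattices. As in
those papers, the factor $\frac12$ appears because it is enough to control
the covering at a scale close to $d^{-1/2}$.

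The earlier bounds in Table~1 come from layered constructions. For a
random lattice, Ordentlich, Regev and Weiss \cite{ORW22} obtained covering
density at most $d^{2+o(1)}$. Theorem~\ref{th:random} lowers this to
$(\frac12+o(1))d\ln d$.

\section{The Lattice Packing-Covering Problem}
\label{sec:paccov}

This problem is also solved for $d\le6$. Ahrend and Sch\"urmann \cite{AS}
proved that the six-dimensional lattice found in \cite{SV} is optimal.
Recent records in low dimensions are in \cite{AD} and \cite{LZ}.

The inequality $\gamma(L)<2$ says that no further ball fits into the
packing given by $L$. Hence $\gamma_d\ge2$ would imply that no densest
sphere packing in dimension $d$ is a lattice packing. Problem~4.1 of
\cite{SV} asks whether such a dimension exists. Rogers \cite{Rog50} proved
$\gamma_d\le3$, and Butler \cite{But} proved $\gamma_d\le2+o(1)$. To our
knowledge, $\gamma_d<2$ was known only for finitely many $d$.
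Corollary~\ref{cor:gamma} establishes it for all large $d$.

By \eqref{eq:functionals} we need a lattice with $2^d\delta(L)>\Theta(L)$.
Klartag \cite{Kla} constructed lattices with $2^d\delta(L)\ge cd^2$. A
further factor $\ln\ln d$ was gained by Abuya, Gargava and Zhao \cite{AGZ}
in infinitely many dimensions, and by Gargava, Gr\"obner and Simkin
\cite{GGS} in all large dimensions. These are results on packing alone,
and our task is to control the covering radius of such a lattice. From
\cite{Kla} we take the Brownian motion of quadratic forms, the count of
the vectors that become short, and the mechanism that decreases the
determinant. Klartag freezes the length of a vector on contact. We slow it
down gradually instead, in the manner of the Dikin walk \cite{KN}.

\section{Random Lattices}
\label{sec:random}

A \textit{random lattice} $L$ is drawn from the
$\mathsf{SL}_d(\R)$-invariant probability measure on the lattices of
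determinant $\kappa_d$. Given $L$, a \textit{random point} $x$ is drawn
from the Haar probability measure of $\R^d/L$.

\subsection{Mean Values and Smooth Coverings}

We rely on two known results.

\begin{proposition}(Siegel \cite{Sie}, Rogers \cite{Rog55})
\label{prop:mean}
Let $1\le j<d$ and let $f\ge0$ be a Borel function on $(\R^d)^j$. Then
\[
\E\sum f(v_1,\dots,v_j)=\kappa_d^{-j}\int f,
\]
where the sum is over the linearly independent $j$-tuples in $L$.
\end{proposition}

In particular, the levels of the nonzero lattice vectors have intensity
$e^s\,ds$. The formula remains true if some prescribed $v_i$ run through
$L+x$ instead of $L$, with $x$ random. Indeed, suppose that $v_1$ is one of
them and subtract it from the others that lie in $L+x$. Averaging over $x$
turns the sum over $v_1$ into $\kappa_d^{-1}\int dv_1$. For almost every
$v_1$ the tuple is independent exactly when the remaining $j-1$ lattice
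vectors are, and the proposition applies to these.

\begin{proposition}(Ordentlich, Regev, Weiss \cite{ORW25}, Th.~1.3)
\label{prop:smooth}
Let $d>25$ and $\alpha,\beta\in(0,1)$. With probability at least $1-\beta$
the following holds for all $s$ with
$e^s\ge2^{112}(\alpha^2\beta)^{-6.5}d^3$. Every closed ball of radius
$e^{s/d}$, with any center, contains between $(1-\alpha)e^s$ and
$(1+\alpha)e^s$ points of $L$.
\end{proposition}

\subsection{Regular Tuples}

\begin{definition}
Let $F\subseteq\R^d$ be a linear subspace. A tuple $(v_1,\dots,v_j)$ of
nonzero vectors is \textit{$F$-regular} if it has the following two
properties.
\begin{enumerate}
\item[(R1)] For all real $\alpha_1,\dots,\alpha_j$,
\[
(1-\theta)\sum\alpha_i^2\le\dist\Bigl(\sum\alpha_i\hat v_i,F\Bigr)^2
\le\Bigl\|\sum\alpha_i\hat v_i\Bigr\|^2\le(1+\theta)\sum\alpha_i^2 .
\]
\item[(R2)] For all disjoint $J,J'\subseteq\{1,\dots,j\}$ with
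$|J|,|J'|\le k$,
\[
\sum_{i\in J,\,i'\in J'}\langle\xi_{v_i},\xi_{v_{i'}}\rangle\le d^{3/4},
\qquad
\sum_{i\in J,\,i'\in J'}
\min\bigl\{\langle\hat v_i,\hat v_{i'}\rangle^4,k^{-2}\bigr\}
\le\frac{4k^2}{d^2}.
\]
\end{enumerate}
\end{definition}

A single vector $v$ is $F$-regular exactly when the orthogonal projection
of $\hat v$ onto $F$ has length at most $\sqrt\theta$.

\begin{proposition}\label{prop:regular}
Let $j\le m$ and $\dim F\le m$. A tuple of $j$ independent uniform unit
vectors fails to be $F$-regular with probability at most
$e^{-\theta^2d/300}$.
\end{proposition}

\begin{proof}
Realize the vectors as the normalized columns of a standard Gaussian
matrix. The singular values of a standard Gaussian $d'\times j$ matrix,
$j\le d'$, lie within $\sqrt j+h$ of $\sqrt{d'}$, except with probability
$2e^{-h^2/2}$ (\cite{DS}, Th.~II.13). We use this with
$h=\theta\sqrt d/10$ for the matrix, for its projection onto $F^\perp$, and
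for each column. Since $\sqrt{m/d}=o(\theta)$, all these singular values
and column lengths lie within $\theta\sqrt d/9$ of $\sqrt d$. So (R1)
holds, except with probability $2(m+2)e^{-\theta^2d/200}$.

Now fix $J,J'$ and condition on the $v_i$ with $i\in J$. We may assume that
$\sum_{i\in J}\langle v_i,y\rangle^2\le2\|y\|^2$ for all $y$, because
otherwise (R1) fails. On the unit sphere consider
\[
f_1(y)=\sum_{i\in J}\langle\xi_{v_i},\xi_y\rangle,\qquad
f_2(y)=\sum_{i\in J}\min\{\langle v_i,y\rangle^4,k^{-2}\}.
\]
By \eqref{eq:xi}, $f_1$ has mean $0$ and Lipschitz constant at most $5$.
The function $f_2$ has mean at most $3k/d^2$ and Lipschitz constant at most
$4k^{-3/2}\sqrt{2k}\le6/k$. By concentration on the sphere, a sum of at
most $k$ independent values of a $\Lambda$-Lipschitz function exceeds its
mean by $h$ with probability at most $2\exp(-dh^2/(Ck\Lambda^2))$
(\cite{Ver}, Th.~5.1.4 and Prop.~2.6.1). We take $h=d^{3/4}$ for $f_1$ and
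$h=k^2/d^2$ for $f_2$. Both probabilities are at most
$2\exp(-d^{3/2}/C)$, and there are at most $3^m$ pairs $J,J'$.
\end{proof}

Proposition~\ref{prop:mean} sees only linearly independent tuples. The
next statement removes this restriction. We call a set of nonzero vectors
\textit{separated} if $\|\hat v\pm\hat v'\|\ge\frac15$, with both signs,
for any two distinct members $v,v'$.

\begin{proposition}\label{prop:indep}
Let $P$ be a separated set disjoint from the subspace $F$, and let
$j_0\ge1$. Suppose that every tuple of at most $j_0$ vectors of $P$ that is
linearly independent modulo $F$ is $F$-regular. Then every subset of $P$
with at most $j_0+1$ elements is linearly independent modulo $F$.
\end{proposition}

\begin{proof}
Otherwise take a shortest nontrivial relation
$\sum_{i=1}^j\alpha_i\hat v_i\in F$, so that $2\le j\le j_0+1$. We may
assume $\alpha_1=1\le|\alpha_i|$ for all $i$. The tuple $(v_2,\dots,v_j)$
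is $F$-regular, hence
\[
(1-\theta)\sum_{i\ge2}\alpha_i^2\le\dist(\hat v_1,F)^2\le1 .
\]
Thus $j=2$ and $|\alpha_2|=1+O(\theta)$. The vector
$\hat v_1+\alpha_2\hat v_2$ equals its projection onto $F$. This has length
$O(\sqrt\theta)$, because each of $v_1,v_2$ is $F$-regular. So $P$ is not
separated.
\end{proof}

\subsection{Good Lattices and Exceptional Points}

\begin{definition}
A lattice $L$ of determinant $\kappa_d$ is \textit{good} if
\begin{enumerate}
\item[(L1)] every nonzero vector of $L$ has level at least $-\ell$;
\item[(L2)] for $s\ge T/10$, the number of points of $L$ in any closed ball
of radius $e^{s/d}$ is within $e^s/d$ of $e^s$;
\item[(L3)] every linearly independent tuple of at most $m$ vectors of
$L\cap D$ is $\{0\}$-regular.
\end{enumerate}
A \textit{chain} for $(L,x)$ is a linearly independent sequence of at most
$m$ vectors of $D\cap(L\cup(L+x))$, divided into consecutive blocks. A
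block is \textit{irregular} if it is not $F$-regular, where $F$ is the span
of the preceding blocks. The point $x$ is \textit{exceptional} if some
chain has at least $r$ irregular blocks.
\end{definition}

\begin{proposition}\label{prop:good}
A random lattice is good with probability $1-o(1)$. For random $L$ and
$x$, the point $x$ is exceptional with probability at most $d^{-d}$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:mean}, (L1) fails with probability at most $1/d$.
So does (L2), by Proposition~\ref{prop:smooth} with $\alpha=\beta=1/d$.
The ball $D$ has volume $e^{16T}\kappa_d$. By Propositions~\ref{prop:mean}
and~\ref{prop:regular}, (L3) fails with probability at most
$m\,e^{16Tm-\theta^2d/300}$. This tends to zero, since
$Tm\le d\ell^{-10}$ and $\theta^2d=d\ell^{-8}$.

For a chain of length $j$ there are at most $8^j$ ways to say which vectors
lie in $L+x$, where the blocks end, and which $r$ blocks are required to be
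irregular. For each choice we apply the mean value formula, and then
Proposition~\ref{prop:regular} to one block after the other. Hence $x$ is
exceptional with probability at most $m\,8^me^{16Tm-r\theta^2d/300}$. This
is less than $d^{-d}$, since $r\theta^2\ge\ell^{3/2}$.
\end{proof}

From now on $W$ contains one vector from each pair $\pm w$ of nonzero
vectors of $L\cap D$. If $L$ is good, then $W$ is separated by (L1). So
(L3) and Proposition~\ref{prop:indep} give
\begin{equation}\label{eq:W}
|W\cap F|\le m\quad\text{for every subspace $F$ of dimension at most $m$.}
\end{equation}

\section{Nearly Independent Vectors in a Coset}
\label{sec:coset}

Let $U_0$ be the set of vectors of $L+x$ with level in $(T/8,16T]$. If $2x$
is close to $L$, then $U_0$ is almost centrally symmetric and only half of
it is useful. We therefore put $\nu(x)=\frac12$ if
$\dist(2x,L)<d^{-1/3}$, and $\nu(x)=1$ otherwise.

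\begin{proposition}\label{prop:coset}
Let $L$ be good, and let $x$ be a point that is not exceptional and has
$\dist(x,L)\ge\frac14$. Then there is a set $U\subseteq U_0$ with the
following properties.
\begin{enumerate}
\item[(U1)] For every nonincreasing function $f\ge0$,
\[
\sum_{u\in U}f(s(u))\ge\nu(x)\sum_{u\in U_0}f(s(u))-e^{T/9}f(T/8).
\]
\item[(U2)] $\|\sum_{u\in U}\alpha_u\hat u\|^2\le2\sum\alpha_u^2$ whenever
at most $k$ of the $\alpha_u$ are nonzero.
\item[(U3)] For every $p\in[0,1]^U$ with $\sum p_u\le6d\ell$,
\[
\sum_{u\ne u'}p_up_{u'}\langle\xi_u,\xi_{u'}\rangle\le d^{4/5}.
\]
\item[(U4)] For every such $p$ and every $q\in[0,(6\ell)^4]^W$,
\[
\sum_{u\in U,\,w\in W}p_uq_w\langle\xi_u,\xi_w\rangle^2
\le Cd\ell\Bigl(d^{-2}\sum_wq_w+\ell^{-12}\Bigr).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
\textit{Step 1: separation.}
All vectors of $U_0\cup W$ have length $1+o(1)$. The sum and the difference
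of two distinct ones have length at least $\frac14$, with the possible
exception of sums $u+u'\in L+2x$ with $u,u'\in U_0$. By (L1) the coset
$L+2x$ contains at most one vector $y$ with $\|y\|<\frac14$. If $y$ exists,
the pairs $\{u,u'\}\subseteq U_0$ with $u+u'=y$ are disjoint, and from each
we delete one member of maximal level. Let $U_1$ be what remains of $U_0$.
Then $P=U_1\cup W$ is separated, and $U_1$ carries at least half of
$\sum_{U_0}f(s(u))$.

If $\nu(x)=1$, every deleted vector satisfies
\[
\|u-y/2\|^2=\tfrac12\|u\|^2+\tfrac12\|u'\|^2-\tfrac14\|y\|^2
\le e^{32T/d}-\tfrac14d^{-2/3}<1 .
\]
In this case, by (L2), we have deleted at most $2e^{T/10}$ vectors.

\smallskip
\textit{Step 2: collecting the irregular tuples.}
We build a chain from $P$ by appending irregular blocks of at most $2k$
vectors for as long as this is possible. Since $2kr\le m$ and $x$ is not
exceptional, we stop after fewer than $r$ blocks. Let $F$ be the span of
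this chain. Every tuple of at most $2k$ vectors of $P$ that is independent
modulo $F$ is $F$-regular, for otherwise we could append it. By
Proposition~\ref{prop:indep},
\begin{equation}\label{eq:allregular}
\text{every tuple of at most $2k$ distinct vectors of $P\setminus F$ is
$F$-regular.}
\end{equation}
We put $U=U_1\setminus F$. Then (U2) follows from (R1).

\smallskip
\textit{Step 3: few vectors lie in $F$.}
We build a second chain, with blocks of size one, from $P\cap F$. If some
vector outside the current span would form an irregular block, we append
it. Otherwise we append any vector outside the current span and call the
step \textit{free}. We continue until the chain spans $F$.

Let $\{0\}=F_1\subset\dots\subset F_n$ be the spans just before the free
steps, and let $F_{n+1}=F$. Then $n\le m$. There are fewer than $r$
irregular blocks, so $\dim F_{i+1}-\dim F_i\le r$. Every
$v\in P\cap(F_{i+1}\setminus F_i)$ is $F_i$-regular, because the step taken
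at $F_i$ was free. Hence the projections of these $\hat v$ onto
$F_{i+1}\cap F_i^\perp$ have mutual distances at least
$\frac15-2\sqrt\theta\ge\frac16$. They lie in a unit ball, so by comparing
volumes there are at most $13^r$ of them. Thus
$|P\cap F|\le m\,13^r=e^{o(T)}$. Together with Step~1 this proves (U1).

\smallskip
\textit{Step 4: from sets to weights.}
For a nonnegative vector $p\ne0$ put $[p]=\max_v p_v+k^{-1}\sum_v p_v$, and
put $[0]=0$. Then $p/[p]$ is a convex combination of indicator vectors of
subsets of the support of $p$ with at most $k$ elements. Let $K(v,v')$ be
one of the two summands in (R2) and let $h$ be the corresponding right-hand
side. By \eqref{eq:allregular},
\begin{equation}\label{eq:weights}
\sum_{v,v'}p_vq_{v'}K(v,v')\le h\,[p]\,[q]
\end{equation}
for all nonnegative $p,q$ with disjoint supports in $P\setminus F$.

Let $U'$ be a uniformly random subset of $U$. The left-hand side of (U3) is
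four times the expected value of the same sum restricted to $u\in U'$,
$u'\notin U'$. By \eqref{eq:weights} it is at most
$4d^{3/4}(1+6d\ell/k)^2\le d^{4/5}$.

For (U4) write $t_{uw}=\langle\hat u,\hat w\rangle^2$. By \eqref{eq:xi} we
have $\langle\xi_u,\xi_w\rangle^2\le2t_{uw}^2+2d^{-2}$, so it suffices to
bound $\sum p_uq_wt_{uw}^2$. We distinguish three kinds of terms.
\begin{enumerate}
\item Let $w\in F$. By (U2) the $k$ largest of the numbers $t_{uw}$,
$u\in U$, have sum at most $2$, and so the others are at most $2/k$. Hence
$\sum_up_ut_{uw}^2\le4+24d\ell/k^2\le5$. By \eqref{eq:W} these terms
contribute at most $5m(6\ell)^4\le Cd\ell^{-16}$.
\item Let $w\notin F$ and $t_{uw}\le1/k$. By \eqref{eq:weights} these terms
contribute at most
\[
4d^{-2}(k+6d\ell)\Bigl(k(6\ell)^4+\sum q_w\Bigr)
\le Cd\ell\Bigl(d^{-1}+d^{-2}\sum q_w\Bigr).
\]
\item Let $w\notin F$ and $t_{uw}>1/k$. Fix $u$ and take any set of at most
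$k$ vectors $w\in W\setminus F$. By (R1) the Gram matrix of $\hat u$ and
these $\hat w$ is within $\theta$ of the identity in operator norm, so
$\sum_w t_{uw}\le\theta^2$ for this set. Therefore fewer than $k$ vectors
$w\in W\setminus F$ have $t_{uw}>1/k$, and for them
$\sum_wt_{uw}^2\le\theta^4$. These terms contribute at most
$6d\ell\,(6\ell)^4\theta^4\le Cd\ell\cdot\ell^{-12}$.
\end{enumerate}
Adding the three bounds gives (U4).
\end{proof}

\section{A Diffusion of Quadratic Forms}
\label{sec:diffusion}

\subsection{The Process}

Let $\eta\in(0,1]$ be a constant, to be chosen in Section~\ref{sec:point}.
We define a barrier $b$ and a weight function $\omega$ by
\[
b=\ln(10^{-5}\eta d^2)-\frac T2,\qquad z_*=\frac1{3\ell},\qquad
\omega(z)=\max\Bigl\{0,\ \frac{16}{\max\{z,z_*\}^4}-1\Bigr\}.
\]
The function $\omega$ is Lipschitz and nonincreasing, vanishes for
$z\ge2$, and is bounded by $(6\ell)^4$.

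Let $Z_t$ be a standard Brownian motion in $\mathcal S_0$, independent of
$(L,x)$. Given $L$, let $X_t\in\mathcal S_0$ solve
\[
dX_t=\Sigma_t^{1/2}dZ_t,\qquad X_0=0,\qquad
\Sigma_t=(I+S_t)^{-1},\qquad
S_t=\sum_{w\in W}q_w(t)\,\xi_w\otimes\xi_w,
\]
where $\xi\otimes\xi$ is the operator $Y\mapsto\langle Y,\xi\rangle\xi$ on
$\mathcal S_0$ and
\[
s_t(v)=s(v)+\langle X_t,\xi_v\rangle,\qquad q_w(t)=\omega(s_t(w)-b).
\]
The coefficient is a bounded Lipschitz function of $X_t$, so there is a
unique strong solution. We refer to \cite{RY} for stochastic calculus. We
call $X_t$ the \textit{damped process}. The \textit{free process} $X_t=Z_t$
is obtained on replacing $\omega$ by $0$. Neither process depends on $x$.

Put $\Omega_t=\sum_wq_w(t)=\trace S_t$. Since
$S_t\succeq q_w(t)\,\xi_w\otimes\xi_w\succeq0$, we have
\begin{equation}\label{eq:sigma}
I-S_t\preceq\Sigma_t\preceq I,\qquad
\langle\Sigma_t\xi_w,\xi_w\rangle\le\frac1{1+q_w(t)}\quad(w\in W).
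\end{equation}
In particular, $\langle X_t,\xi_v\rangle$ is a continuous martingale with
quadratic variation at most $t$. Let $G$ be a standard normal variable. A
time change and the reflection principle give, conditionally on $L$, for
$h\ge0$ and either sign,
\begin{equation}\label{eq:tail}
\Prob\Bigl(\max_{t'\le t}\pm\langle X_{t'},\xi_v\rangle\ge h\Bigr)
\le\Prob\bigl(\sqrt t\,|G|\ge h\bigr)\le e^{-h^2/(2t)}.
\end{equation}

The quadratic form we are after is
\begin{equation}\label{eq:Q}
Q=I+\frac{2X_T}{\sqrt{d(d-1)}},\qquad\text{so that}\qquad
Q[v]=e^{2s(v)/d}\Bigl(1+\frac2d\langle X_T,\xi_v\rangle\Bigr)
\le e^{2s_T(v)/d}.
\end{equation}

\begin{proposition}\label{prop:shape}
For a random lattice and either process, the following statements hold with
probability $1-o(1)$.
\begin{enumerate}
\item $\|Q-I\|_{\mathrm{op}}\le12\sqrt{T/d}$. In particular, $Q$ is
positive definite.
\item $-T-o(1)\le\ln\det Q\le-T+\frac2{d(d-1)}\int_0^T\Omega_t\,dt+o(1)$.
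\item $Q[v]\ge1$ for all $v\in L\setminus D$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $H=Q-I$. The unit sphere has a $\frac14$-net with at most $9^d$ points,
and $\|H\|_{\mathrm{op}}$ is at most twice the maximum of $|H[v]|$ on this
net. So \eqref{eq:tail} with $h=3\sqrt{dT}$ gives the first statement.

By It\^o's formula,
$\|X_T\|^2-\int_0^T\trace\Sigma_t\,dt=2\int_0^T\langle X_t,dX_t\rangle$.
The right-hand side has mean zero and variance at most
$4\int_0^TNt\,dt=2NT^2$. With probability $1-o(1)$ its absolute value is at
most $d^{3/2}$, and then
\[
\trace H^2=\frac{4\|X_T\|^2}{d(d-1)}
=2T-\frac4{d(d-1)}\int_0^T\trace(I-\Sigma_t)\,dt+o(1).
\]
Here $0\le\trace(I-\Sigma_t)\le\Omega_t$ by \eqref{eq:sigma}. Since
$\trace H=0$, we have
$\ln\det Q=-\frac12\trace H^2+O(\|H\|_{\mathrm{op}}\trace H^2)$. The error
term is $o(1)$, and the second statement follows.

Let $v\in L$ have level $s\in(16T,d/2]$. Then $e^{-2s/d}\le1-s/d$, so
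$Q[v]<1$ implies $\langle X_T,\xi_v\rangle<-s/2$. By \eqref{eq:tail} this
has probability at most $e^{-s^2/(8T)}\le e^{-2s}$. By
Proposition~\ref{prop:mean} the expected number of such $v$ with $Q[v]<1$
is at most $e^{-16T}$. Vectors of level above $d/2$ have $\|v\|^2>e$, and
for them $Q[v]\ge1$ follows from the first statement.
\end{proof}

\subsection{The Barrier}

\begin{proposition}\label{prop:barrier}
For a random lattice and the damped process, the following holds with
probability at least $\frac45-o(1)$. The lattice is good, $s_T(w)\ge b$ for
all $w\in W$, and $\int_0^T\Omega_t\,dt\le\eta d^2$.
\end{proposition}

\begin{proof}
Let $\E'$ denote expectation restricted to the event that $L$ is good. For
$w\in W$ put $z_w(t)=s_t(w)-b$. By (L1) we have $z_w(0)>2$. Let
$\sigma_w\le\sigma_w'$ be the first times at which $z_w$ reaches $2$ and
$z_*$, respectively. By \eqref{eq:tail} and Proposition~\ref{prop:mean},
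\[
n(t):=\E'\,\bigl|\{w\in W:\sigma_w\le t\}\bigr|
\le\frac12\int_{\R}e^s\,\Prob\bigl(s\le b+2+\sqrt t\,|G|\bigr)\,ds
\le e^{b+2+t/2}.
\]

The function $\Phi(z)=e^{1/z}$ satisfies
\[
\frac{\Phi''(z)}{\Phi(z)}=\frac{1+2z}{z^4}\le\frac{1+\omega(z)}2
\qquad(z\ge z_*).
\]
By \eqref{eq:sigma} and It\^o's formula,
$e^{-t/4}\Phi(z_w(t\wedge\sigma_w'))$ is therefore a bounded
supermartingale. Put
\[
\Psi_t=\sum_{w:\ \sigma_w\le t}\Phi(z_w(t\wedge\sigma_w')).
\]
Optional stopping at $\sigma_w\wedge t$ yields
\[
\E'\Psi_t\le e^{1/2}\,\E'\sum_{w:\ \sigma_w\le t}e^{(t-\sigma_w)/4}
=e^{1/2}\Bigl(n(t)+\frac14\int_0^te^{(t-t')/4}n(t')\,dt'\Bigr)
\le25\,e^{b+t/2}.
\]

If $\sigma_w'\le T$ for some $w$, then $\Psi_T\ge\Phi(z_*)=d^3$. As
$\E'\Psi_T\le d^2$, the probability that $L$ is good and this happens is at
most $1/d$. Next, $\omega(z)\le16z^{-4}\le384\,\Phi(z)$ for $z\ge z_*$.
Moreover $q_w(t)=0$ before $\sigma_w$, and $q_w(t)\le\omega(z_*)$ at all
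times. Hence $\Omega_t\le384\,\Psi_t$ and
\[
\E'\int_0^T\Omega_t\,dt\le19200\,e^{b+T/2}\le\tfrac15\eta d^2 .
\]
Markov's inequality and Proposition~\ref{prop:good} finish the proof.
\end{proof}

\section{Covering a Single Point}
\label{sec:point}

We fix $0<\eps\le\frac1{100}$ and put
\[
V=\bigl(\tfrac12+5\eps\bigr)d\ell,\qquad a=\ln V-\frac T2 .
\]
Under the free process one expects about $V$ vectors $u\in L+x$ with
$s_T(u)\le a$. If these events were independent, none of them would occur
with probability about $e^{-V}$. We prove a bound of this kind for both
processes.

\begin{proposition}\label{prop:point}
There is an $\eta=\eta(\eps)\in(0,1]$ such that the following holds for
either process. Fix $L$, $x$ and $U$ as in Proposition~\ref{prop:coset}.
Then
\[
\Prob\Bigl(\int_0^T\Omega_t\,dt\le\eta d^2\ \text{ and }\
\bigl|\{u\in U:s_T(u)\le a\}\bigr|<k\Bigr)\le e^{-(\nu(x)-5\eps)V}.
\]
\end{proposition}

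\begin{proof}
\textit{Step 1: test functions.}
Let $\psi(y)=1/(1+e^{2y})$. Let $\chi$ be a smooth nonincreasing function
equal to $1-\eps$ on $(-\infty,-\eps]$ and to $0$ on $[0,\infty)$. Then
\[
\int\psi(y)e^y\,dy=\frac\pi2,\qquad\int\chi(y)e^y\,dy\ge1-2\eps .
\]
Let $\phi$ be either $\psi$ or $-\chi$. It is monotone, $1+\phi\ge\eps$,
and $|\phi|,|\phi'|,|\phi''|\le A\psi$ for a constant $A=A(\eps)$. For
$0\le t\le T$ put
\[
\phi_t(s)=\E\,\phi\bigl(s-a+\sqrt{T-t}\,G\bigr),
\]
and define $\psi_t$ and $\chi_t$ in the same way. Then
$\partial_t\phi_t+\frac12\phi_t''=0$, the function $\phi_t$ is monotone,
and
\begin{equation}\label{eq:envelope}
1+\phi_t\ge\eps,\qquad|\phi_t|,\ |\phi_t'|,\ |\phi_t''|\le A\psi_t .
\end{equation}
From $\psi(y)\le e^{-y}$ we get $\psi_0(s)\le Ve^{-s}$.

\smallskip
\textit{Step 2: initial values.}
By (L2), for $s\ge T/8$ the number of vectors of $L+x$ of level at most $s$
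is within $e^s/d$ of $e^s$. Integrating by parts and using
$|\phi_0(s)|,|\phi_0'(s)|\le AVe^{-s}$, we find
\[
\Bigl|\sum_{u\in U_0}\phi_0(s(u))-\int_{T/8}^{16T}\phi_0(s)e^s\,ds\Bigr|
\le\frac{AV(2+16T)}d=o(V).
\]
Completing the square in the Gaussian density shows that the integral
equals
\[
V\int_\R\phi(y)e^y\,
\Prob\bigl(T/8<y+a+T+\sqrt T\,G\le16T\bigr)\,dy .
\]
As $a+T=T/2+\ln V$, the probability tends to $1$ for each $y$. By dominated
convergence the sum over $U_0$ is $V(\int\phi(y)e^y\,dy+o(1))$. We have
$e^{T/9}\chi_0(T/8)=o(V)$, so (U1) and $U\subseteq U_0$ give
\begin{equation}\label{eq:initial}
\sum_{u\in U}\chi_0(s(u))\ge(\nu(x)-3\eps)V,\qquad
\sum_{u\in U}\psi_0(s(u))\le2V .
\end{equation}

\smallskip
\textit{Step 3: an approximate martingale.}
Put
\[
p_u=\psi_t(s_t(u)),\quad Y_t=\sum_{u\in U}p_u,\qquad
h_u=1+\phi_t(s_t(u)),\quad \Pi_t=\prod_{u\in U}h_u .
\]
Let $\tau$ be the first time $t$ at which $Y_t\ge6V$, or
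$\int_0^t\Omega_{t'}\,dt'\ge2\eta d^2$, or $t=T$. Write
$g_u=\phi_t'(s_t(u))/h_u$ and
$\Delta_u=1-\langle\Sigma_t\xi_u,\xi_u\rangle$. By \eqref{eq:sigma},
\begin{equation}\label{eq:defect}
0\le\Delta_u\le\sum_{w\in W}q_w(t)\langle\xi_u,\xi_w\rangle^2 .
\end{equation}
By It\^o's formula and the heat equation for $\phi_t$, the process $\Pi_t$
has drift $\beta_t\Pi_t$, where
\[
2\beta_t=-\sum_u\Delta_u\frac{\phi_t''(s_t(u))}{h_u}
+\sum_{u\ne u'}g_ug_{u'}\langle\Sigma_t\xi_u,\xi_{u'}\rangle .
\]
We apply $\Sigma_t\preceq I$ to the vector $\sum g_u\xi_u$ and subtract the
diagonal terms. This gives
\[
\sum_{u\ne u'}g_ug_{u'}\langle\Sigma_t\xi_u,\xi_{u'}\rangle
\le\sum_{u\ne u'}g_ug_{u'}\langle\xi_u,\xi_{u'}\rangle
+\sum_ug_u^2\Delta_u .
\]
For $t\le\tau$ we have $p\in[0,1]^U$ and $\sum p_u\le6V\le6d\ell$. By
\eqref{eq:envelope}, both $|g_u|$ and $|\phi_t''(s_t(u))|/h_u$ are at most
$Ap_u/\eps$. All $g_u$ have the same sign, so (U3) applies to the weights
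$\eps|g_u|/A$. Using also \eqref{eq:defect} and (U4), we obtain
\[
\beta_t\le A'\Bigl(d^{4/5}+\sum_up_u\Delta_u\Bigr)
\le A''d\ell\bigl(d^{-2}\Omega_t+\ell^{-12}\bigr),
\]
where $A',A''\ge1$ depend only on $\eps$, and not on $\eta$. We choose
$\eta=\eps/(8A'')$. Then
\[
\int_0^\tau\beta_t\,dt\le A''d\ell\,(2\eta+\ell^{-2})\le\eps V .
\]
The process $\Pi_t\exp(-\int_0^t\beta_{t'}\,dt')$ is a positive local
martingale, hence a supermartingale. Therefore
\begin{equation}\label{eq:product}
\E\,\Pi_\tau\le e^{\eps V}\Pi_0
\le\exp\Bigl(\eps V+\sum_{u\in U}\phi_0(s(u))\Bigr).
\end{equation}

\smallskip
\textit{Step 4: conclusion.}
First take $\phi=\psi$. Since $1+p\ge2^p$ for $p\in[0,1]$, we have
$\Pi_\tau\ge2^{Y_\tau}$. By \eqref{eq:initial} and \eqref{eq:product},
\[
\Prob(Y_\tau\ge6V)\le2^{-6V}e^{3V}\le e^{-V}.
\]
Now take $\phi=-\chi$. If the event in the proposition occurs and
$Y_\tau<6V$, then $\tau=T$ and fewer than $k$ factors of $\Pi_T$ differ
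from $1$. So $\Pi_\tau\ge\eps^k$. By \eqref{eq:initial} and
\eqref{eq:product} this has probability at most
$\eps^{-k}e^{-(\nu(x)-4\eps)V}$. Since $k=o(V)$, the two probabilities add
up to at most $e^{-(\nu(x)-5\eps)V}$.
\end{proof}

\section{Results}
\label{sec:results}

\subsection{Covering All Points}

We keep $\eps$, $V$, $a$ and $\eta$ from Section~\ref{sec:point}. Let
$\mathcal G$ be the event that $L$ is good, that
$\int_0^T\Omega_t\,dt\le\eta d^2$, and that the three statements of
Proposition~\ref{prop:shape} hold. On $\mathcal G$ we define the lattice
$L'=Q^{1/2}L$. It satisfies
\begin{equation}\label{eq:det}
e^{-T/2-o(1)}\le\det L'/\kappa_d\le e^{-T/2+\eta+o(1)}.
\end{equation}

\begin{proposition}\label{prop:all}
For either process, the probability that $\mathcal G$ occurs and
$\Theta(L')>(\frac12+6\eps)d\ln d$ tends to zero.
\end{proposition}

\begin{proof}
Call $x$ \textit{well covered} if $\dist(x,L)<\frac14$, or if there are
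$u_1,\dots,u_k\in L+x$ with
\[
Q[u_i]\le e^{2a/d}\quad(1\le i\le k)\qquad\text{and}\qquad
\|u_1+\dots+u_k\|\le2\sqrt k .
\]
By \eqref{eq:Q} and (U2), any $k$ distinct vectors $u\in U$ with
$s_T(u)\le a$ have these properties.

Doubling preserves the measure on $\R^d/L$, so the points with
$\nu(x)=\frac12$ have measure at most $d^{-d/3}$. By
Propositions~\ref{prop:good} and~\ref{prop:point}, the probability that
$\mathcal G$ occurs and a random point is not well covered is at most
\[
d^{-d}+e^{-(1-5\eps)V}+d^{-d/3}e^{-(1/2-5\eps)V}\le3\,d^{-(1/2+2\eps)d}.
\]
We apply Fubini's theorem and Markov's inequality. On $\mathcal G$, apart
from an event of probability $o(1)$, the points that are not well covered
have measure at most $d^{-(1/2+\eps)d}$. Suppose that this is the case.

By (L1) a ball of radius $\rho=d^{-1/2}\ell^{-16}$ embeds into $\R^d/L$.
Its measure is $\rho^d>d^{-(1/2+\eps)d}$. So every $y\in\R^d$ can be
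written as $y=x+z$ with $x$ well covered and $\|z\|\le\rho$. If
$\dist(x,L)<\frac14$, then some $v\in L+y$ has
$Q[v]\le\frac12\le e^{2a/d}$. Otherwise the vectors $u_i+z$ lie in $L+y$,
and $\|Q\|_{\mathrm{op}}\le2$ gives
\[
\frac1k\sum_{i=1}^kQ[u_i+z]\le e^{2a/d}+\frac{8\rho}{\sqrt k}+2\rho^2
=e^{2a/d}\bigl(1+o(1/d)\bigr).
\]
Hence $\mu(L')^d\le e^{a+o(1)}$. By \eqref{eq:det} we get
$\Theta(L')\le e^{a+T/2+o(1)}=(1+o(1))V$.
\end{proof}

\subsection{New Bounds}

\begin{theorem}\label{th:main}
For every $\eps>0$ there are $c>0$ and $d_0$ such that in every dimension
$d\ge d_0$ some lattice $L'$ satisfies
\[
\Theta(L')\le\bigl(\tfrac12+\eps\bigr)d\ln d\qquad\text{and}\qquad
\delta(L')\ge c\,d^2\,2^{-d}.
\]
In particular, $\Theta_d\le(\frac12+o(1))\,d\ln d$.
\end{theorem}

\begin{proof}
It suffices to prove this for $\eps\le\frac1{100}$ and with $6\eps$ in
place of $\eps$. We use the damped process. By
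Propositions~\ref{prop:shape}, \ref{prop:barrier} and~\ref{prop:all} there
is an outcome in $\mathcal G$ with $\Theta(L')\le(\frac12+6\eps)d\ln d$ and
with $s_T(w)\ge b$ for all $w\in W$.

For $w\in W$ both $|s(w)|$ and $|b|$ are $O(T)$. So \eqref{eq:Q} gives
\[
Q[w]^{d/2}\ge e^{s(w)}\Bigl(1+\frac2d\bigl(b-s(w)\bigr)\Bigr)^{d/2}
\ge e^{b-O(T^2/d)}.
\]
For $v\in L\setminus D$ we have $Q[v]^{d/2}\ge1>e^b$. Thus
$(2\lambda(L'))^d\ge e^{b-o(1)}$, and by \eqref{eq:det}
\[
2^d\delta(L')\ge e^{b+T/2-\eta-o(1)}\ge10^{-6}\eta\,d^2 .\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:gamma}
There is an absolute constant $C$ such that, for all large $d$,
\[
\gamma_d\le2\Bigl(\frac{C\ln d}d\Bigr)^{1/d}
=2-\frac{2(\ln d-\ln\ln d)}d+O\Bigl(\frac1d\Bigr).
\]
In particular, $\gamma_d\ge2$ holds in at most finitely many dimensions.
\end{corollary}

\begin{proof}
Apply \eqref{eq:functionals} to the lattice of Theorem~\ref{th:main} with
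$\eps=\frac12$.
\end{proof}

If only the covering matters, the deformation is invisible in the result.

\begin{theorem}\label{th:random}
For every $\eps>0$, a random lattice $L\subseteq\R^d$ satisfies
$\Theta(L)\le(\frac12+\eps)d\ln d$ with probability tending to $1$ as
$d\to\infty$.
\end{theorem}

\begin{proof}
Again we may take $\eps\le\frac1{100}$ and prove the bound with $6\eps$. We
use the free process. Then $\Omega_t=0$, so $\mathcal G$ has probability
$1-o(1)$ by Propositions~\ref{prop:good} and~\ref{prop:shape}. By
Proposition~\ref{prop:all}, with probability $1-o(1)$ the form $Q$ is
positive definite and $\Theta(Q^{1/2}L)\le(\frac12+6\eps)d\ln d$.

Now $Q$ is independent of $L$. For each positive definite $Q$, the matrix
$Q^{1/2}$ is a multiple of an element of $\mathsf{SL}_d(\R)$. Hence, given
such a $Q$, the density $\Theta(Q^{1/2}L)$ has the same distribution as
$\Theta(L)$.
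\end{proof}

\subsection{Open Questions}

Corollary~\ref{cor:gamma} cannot be improved much without progress on
sphere packings. Suppose that $\gamma(L)\le2d^{-(1+\alpha)/d}$ for a fixed
$\alpha>0$. By \eqref{eq:functionals} and the bound of \cite{CFR}, the
lattice $L$ then has $2^d\delta(L)\ge d^{2+\alpha}/C$. The best known
general lower bound \cite{GGS} has order $d^2\ln\ln d$.

Our proof requires a very large dimension, which we have not computed. So
Problem~4.1 of \cite{SV} remains open in a finite range of dimensions.

\begin{question}
Is $\gamma_d<2$ for every $d$?
\end{question}

We have not proved a lower bound to match Theorem~\ref{th:random}.

\begin{question}
Does $\Theta(L)/(d\ln d)$ tend to $\frac12$ in probability for a random
lattice $L$?
\end{question}

\end{document}
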